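\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Prescribing the Dynamics on Fatou Components]{Prescribing the Dynamics of Entire Functions on Their Fatou Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a discrete subset of the plane. We show that a map $h:S\to S$ is the action of a transcendental entire function on the set of all its Fatou components, with one point of $S$ in each component, if and only if $h$ is onto. This is a counterpart, for the Fatou set, of a theorem of Bishop and Lazebnik \cite{BL} on the postsingular set. The proof rests on a method for carrying a critical value of a partially defined map around a loop, up to combinatorial equivalence, while changing the map as little as we wish on a given compact set.
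\end{abstract}

\maketitle

\section{Introduction}

The \emph{Fatou set} of an entire function $f$ is the largest open set on which the iterates $f^n$ form a normal family, and the \emph{Julia set} is its complement. The components of the Fatou set are the \emph{Fatou components}. There are at most countably many, and $f$ sends each of them into a Fatou component. Thus $f$ induces a self-map of a countable set, and by Picard's theorem this self-map is onto.

For a rational function the induced map is restricted in several further ways: every orbit is finite \cite{Sul}, there are finitely many cycles, and the number of components is $0$, $1$, $2$ or infinite (see \cite{CG}). We ask which maps occur for transcendental entire functions. Our main result says that Picard's theorem is the only obstruction:

\begin{thm}\label{main}
Let $S\subset\C$ be a non-empty set without finite accumulation points, and let $h:S\to S$ be onto. Then there is a transcendental entire function $f$ whose Fatou components can be indexed as $(U_s)_{s\in S}$, without repetition, so that $s\in U_s$ and $f(U_s)\subset U_{h(s)}$ for all $s\in S$. The periodic components are attracting basins.
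\end{thm}

\noindent The model for this statement is the main theorem of \cite{BL}:

\begin{thm}\label{BLthm}
Let $S\subset\C$ be a discrete set with at least four points, let $h:S\to S$ be arbitrary, and let $\varepsilon>0$. Then some transcendental meromorphic function has a postsingular set that is an $\varepsilon$-perturbation of $S$, and acts on this set as $h$ acts on $S$.
\end{thm}

Theorem \ref{BLthm} followed a result of DeMarco, Koch and McMullen \cite{DKM} for rational maps, and was extended to planar domains in \cite{BLU}. Parts of the Fatou set have been prescribed by approximation theory since the work of Eremenko and Lyubich \cite{EL}; see \cite{MRW} and \cite{EMR} for recent results. Those constructions supply certain components, and an approximating function will in general have many others.

Theorem \ref{main} accounts for every component. For example, the whole Fatou set can be one cycle of any length, or one wandering orbit $(U_n)_{n\in\mathbb Z}$ with $f^{-1}(U_{n+1})=U_n$. Every component can have exactly $m$ preimage components, for any $m$, and these behaviours can be mixed at will.

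The difficulty comes from the finite fibres of $h$, which force infinitely many preimages of a point into one component. When $h$ is the identity, all components are completely invariant. Baker \cite{Bak} stated that a transcendental entire function has at most one such component, but Duval found a gap in the proof. Rempe-Gillen and Sixsmith \cite{RS} then constructed disjoint simply connected domains with connected preimages under $e^z+z$. Their domains are not invariant, and the dynamical question was left open there.

We now sketch the proof. The function $f$ is a limit of maps $g:\Om\to B$, where $B$ is a disc and $\overline\Om\subset B$. Finitely many of the future components are present as domains $W_s$. Those in $\Om$ reach $\partial\Om$ at a logarithmic singularity, which we call a gate. Through its gate, $W_s$ can be extended along any arc outside $\Om$ by a perturbation that is small on compact sets.

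The main task is to join a stray component $Q$ of $g^{-1}(W_{h(s)})$ to $W_s$. This happens when $W_{h(s)}$ absorbs a critical value along an arc whose two lifts lead to $Q$ and to $W_s$. As in \cite{RS}, from which we take this idea, the arc must wind around other critical values. It therefore crosses the region where $g$ has already been fixed. There it can lie in $W_{h(s)}$ only if its image lies in $W_{h^2(s)}$, and so on, and these images cross one another and the gates. Proposition \ref{drag} deals with all the crossings at once, by repeatedly opening a new gate and closing the old one.

Sections \ref{conf} and \ref{models} set up the surgery and its combinatorial description. Section \ref{moving} proves Proposition \ref{drag}, and Section \ref{joining} uses it to join components. In Section \ref{enlarging} we enlarge $\Om$, and in Section \ref{limit} we pass to the limit.

The construction gives no bound on the growth of $f$, and we leave open the following:

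\begin{question}
Which maps $h$ occur for entire functions of finite order? Which degrees can be prescribed for the maps $f:U_s\to U_{h(s)}$?
\end{question}

\section{Configurations and surgery}\label{conf}

Fix $S$ and $h$ as in Theorem \ref{main}. We refer to points of $S$ as \emph{labels}. A finite set $\Lambda\subset S$ is \emph{admissible} if the points of $T=h(\Lambda)\setminus\Lambda$ have infinite, pairwise disjoint forward orbits which avoid $\Lambda$. Labels in $\Lambda$ are \emph{active} and labels in $T$ are \emph{terminal}. A label with a finite orbit is \emph{preperiodic}. Every finite set lies in an admissible one: add the finite orbits, and follow the other orbits until those that are going to merge have reached a common point beyond the given set.

Let $B=D(0,R)$, and let $\Om$ be a Jordan domain with $\overline\Om\subset B$. A holomorphic map $g:\Om\to B$ is \emph{tame} if, as a surface spread over $B$, it has finitely many algebraic and logarithmic branch points and no other singularities.

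The \emph{helicoid} $H_a$ is the universal cover of $B\setminus\{a\}$, viewed as a half-plane on which the deck group acts by translations. A logarithmic branch point over $a$ corresponds to one point of $\partial\Om$, which we call a \emph{gate}. A neighborhood of the gate is isomorphic over $B$ to a neighborhood of $\infty$ in $H_a$. The part of it over a small disc about $a$ is a \emph{tract}.

\begin{defn}\label{defconf}
A \emph{configuration} consists of a tame map $g:\Om\to B$, an admissible set $\Lambda$, and disjoint simply connected domains $W_s$, $s\in\Lambda\cup T$, with the following properties.
\begin{enumerate}[(1)]
\item For $s\in T$, the $W_s$ are Jordan domains with disjoint closures in $B\setminus\overline\Om$. The rest of $B\setminus\overline\Om$ is the \emph{margin}.
\item For $s\in\Lambda$, $W_s$ is a component of $g^{-1}(W_{h(s)})$. Each cycle in $\Lambda$ corresponds to the immediate basin of an attracting cycle.
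\item Each active $W_s$ contains a tract of exactly one gate, and there are no other gates.
\item Every critical value $x_0$ outside the $W_s$ is \emph{free}: it is the image of just one critical point, which is simple, and its orbit $x_0,\dots,x_m$ ends in the margin. These orbits, called \emph{chains}, are pairwise disjoint.
\end{enumerate}
\end{defn}

The \emph{depth} of a point is the number of iterates it needs to leave $\Om$. Thus $x_i$ has depth $m-i$. We can choose closed Jordan discs $D_s\subset W_s$, as large as we like, whose interiors contain the singular values in $W_s$, and with $g(D_s)\subset\inte D_{h(s)}$ for $s\in\Lambda$.

A neighborhood of $g$ is specified by compact sets $C\subset\Om$ and $K_s\subset W_s$ and a number $\varepsilon>0$. It consists of the configurations $g'$ with $\Lambda'\supset\Lambda$, $\Om'\supset C$, $W_s'\supset K_s$ and $|g'-g|<\varepsilon$ on $C$. When we perturb $g$, the discs $D_s$ determine the new domains $W_s$, and the chains move slightly. In the middle of a construction we allow extra gates, and extra singular values in the margin.

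\begin{lem}\label{graft}
Let $X$ be a disc with center $o$, and let $\Om_n$ be Jordan domains with $X\subset\Om_n\subset B$. Let $E_n$ be a union of boundedly many continua that meet $\partial\Om_n$ and have diameters tending to $0$. Let $Y_n$ be a simply connected hyperbolic surface containing $\Om_n\setminus E_n$, such that sequences tending to $\partial\Om_n\setminus E_n$ leave every compact subset of $Y_n$. Let $\psi_n:Y_n\to\Om_n$ be conformal, with $\psi_n(o)=o$ and $\psi_n'(o)>0$.

Then $\psi_n\to\mathrm{id}$ locally uniformly in $X$. If $\Om_n=\Om$ is fixed and $E_n$ shrinks to a finite set, the convergence is uniform on $\Om$ outside any neighborhood of that set.
\end{lem}

\begin{proof}
Transfer to the unit disc by Riemann maps sending $o$ to $0$. By Beurling's estimate for harmonic measure (see \cite{Pom}), the continua still have diameters tending to $0$. We may assume that they converge to finitely many points of the circle. By reflection, the $\psi_n$ become univalent maps on domains exhausting the sphere minus these points. They fix $0$ and $\infty$ and send the circle into itself. Every limit is therefore a M\"obius map that preserves the disc and fixes $0$ with positive derivative, so it is the identity.
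\end{proof}

We apply this to three surgeries. In the first two, $\lambda$ is an arc in $\Om$ that ends on $\partial\Om$ and is mapped injectively onto an arc $\beta$ from a point $v$ to $\partial B$.

\smallskip
\noindent\emph{Opening.} Cut $\Om$ along $\lambda$. Cut $H_v$ along a lift of $\beta$, and attach its two halves to the two sides of $\lambda$. This creates a gate over $v$.

\smallskip
\noindent\emph{Attaching a leaf.} Let $a\notin\beta$. Cut $\Om$ along $\lambda$ and $H_a$ along a lift of $\beta$, and glue crosswise. This creates a gate over $a$ and a simple critical point over $v$.

\smallskip
\noindent\emph{Closing.} At a gate over $a$, take two lifts of an arc from $a$ to $\partial B$, one far out on each side. Discard the sheets beyond them and glue the two lifts together along a \emph{seam}. This replaces the gate by a critical point of high order.
\smallskip

In each case we map the new surface conformally onto $\Om$ and obtain a tame map. By Lemma \ref{graft}, it is as close to $g$ as we wish on compact sets if $\lambda$ is short, or the order of the closing is large. The seam is then short as well.

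The next lemma is a version of the method of exposing boundary points, due to Forstneri\v c and Wold \cite{FW}.

\begin{lem}\label{stretch}
Let $\zeta\in\partial\Om$, let $V$ be a Jordan domain with $\overline V\cap\overline\Om=\emptyset$, and let $x\in V$. Let $\eta$ be an arc joining $\zeta$ to $\partial V$ outside these domains. For $\tilde x\in\Om$ near $\zeta$ there is a conformal map $\psi$ from $\Om$ onto the union of $\Om$, $V$ and a channel along $\eta$, with $\psi(\tilde x)=x$. As $\tilde x\to\zeta$, the channel shrinks to $\eta$ and $\psi\to\mathrm{id}$ locally uniformly.

Instead of $\psi(\tilde x)=x$, we may require $\psi(\zeta)$ to be a given point of $\partial V\setminus\eta$.
\end{lem}

\begin{proof}
Let $\Om_r$ be such a union with a channel of width $r$, depending continuously on $r$. Let $\psi_r:\Om\to\Om_r$ be conformal and normalized at a point $o$. By Carath\'eodory's kernel theorem, $\psi_r\to\mathrm{id}$ as $r\to0$. Short crosscuts around $\zeta$ separate $V$ from $o$, so $\psi_r^{-1}(V)$ shrinks to $\zeta$ by Beurling's estimate.

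The hyperbolic distance from $o$ to $\psi_r^{-1}(x)$ is continuous in $r$ and tends to infinity. Choose $r$ so that it equals the distance from $o$ to $\tilde x$. Precompose $\psi_r$ with the hyperbolic rotation about $o$ that takes $\tilde x$ to $\psi_r^{-1}(x)$. The angle of this rotation tends to $0$. A small rotation also gives the last claim.
\end{proof}

The map $g'=g\circ\psi^{-1}$ has the same singular values as $g$. Suppose $\zeta$ is a gate over $a$. If $\tilde x$ tends to $\zeta$ radially, then any given compact subset of $V$ eventually lies in any given tract of $g'$ at this gate. We say that the gate \emph{absorbs} $V$ along $\eta$. Alternatively, given $w\in B\setminus\{a\}$, we can let $\tilde x$ run through preimages of $w$ on either side of the gate. Then $g'(x)=w$. A terminal domain absorbs a disc along an arc simply by being enlarged.

\section{Combinatorial models}\label{models}

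We now collapse the domains $W_s$ to points and keep only topological information, in the spirit of Thurston's theory \cite{DH}. All arcs are tame and meet in finitely many points unless they share a subarc.

A \emph{model} consists of Jordan domains $\overline\Om\subset B$, a branched covering $F:\overline\Om\to\overline B$ of finite degree, an admissible set $\Lambda$, and the following data.

First, there are distinct points $p_s$, $s\in\Lambda\cup T$. For $s\in\Lambda$ we have $p_s\in\Om$ and $F(p_s)=p_{h(s)}$, and for $s\in T$ we have $p_s\in B\setminus\overline\Om$. Every other critical value is free, as in Definition \ref{defconf}. The $p_s$ and the points of the chains are the \emph{marked points}. One further preimage $q$ of some $p_t$ may be distinguished. Marked points, critical points and $q$ are \emph{special}.

Second, each active label has a \emph{slit} $\tau_s$. This is an arc from $p_s$ to $\partial\Om$ on which $F$ is injective and which contains no special point but $p_s$. The slits are disjoint.

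To \emph{blow up} $\tau_s$ (compare \cite{PT}), cut along it and insert finitely many copies of $B\setminus F(\tau_s)$. Squeeze them into a thin neighborhood of $\tau_s$, called the \emph{zone}, so that one of the new edges lies on $\tau_s$ and serves as the slit. The sheets may be put on either side of the slit, or on both. They form part of a helicoid over $p_{h(s)}$. So, given any arc from $p_{h(s)}$ to $\partial B$, a zone with enough sheets contains lifts of it on both sides of the slit.

A \emph{deformation} is a continuous family of models. Two models are \emph{equivalent} if they have blow-ups that can be deformed into one another. Suppose two possible slits for $s$ bound a region without special points, which we call a \emph{fan}. A fan is part of a helicoid, so blowing up either side gives the same surface. Hence moving a slit across a fan does not change the equivalence class.

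A configuration has a \emph{type}, which is a model defined up to equivalence. To obtain it, close all gates with a large order, topologically, changing $g$ only near the gates. Choose $p_t\in\inte D_t$. On each component of the preimage of $D_t$, change the map, keeping its boundary values, so that $p_t$ has a single preimage. On the component containing $D_s$, let this preimage be $p_s$. The seams, prolonged to the $p_s$, are the slits. Increasing the order of a closing amounts to a blow-up.

The type depends only on the surface over $B$ and on the isotopy class of its embedding in $B$ relative to the marked points. That class is determined by the restriction of the embedding to a closed disc containing all the marked points of $\Om$. Consequently, the small conformal adjustments of Section \ref{conf} do not affect the type. In particular, stretching $\Om$ by Lemma \ref{stretch}, away from all marked points, does not change it.

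A \emph{spoke} $\sigma_s$ is an arc from $p_s$ to $\partial B$ that contains no other marked point. For active $s$ it consists of $\tau_s$ and an arc outside $\Om$, and for terminal $s$ it lies outside $\overline\Om$. In a configuration, a spoke corresponds to an arc that runs through $W_s$ (to the gate, if $s$ is active) and continues through the margin.

A model is \emph{stationary} if disjoint spokes have been chosen with
\[ F(\tau_s)=\sigma_{h(s)}\qquad (s\in\Lambda). \]
Every model is equivalent to a stationary one. Indeed, choose spokes, blow up until the zone of $\tau_s$ contains a lift of $\sigma_{h(s)}$, and deform $F$ in the zone to bring this lift to $\tau_s$. Left and right will refer to spokes oriented towards $\partial B$. A \emph{parallel} is an arc running along one side of a spoke, always taken as close to it as needed.

The components of $F^{-n}(B)$ are the \emph{pieces of level $n$}. In a deformation their boundaries move by an isotopy and avoid the marked points. In a stationary model, $\sigma_s\cap F^{-n}(B)$ is empty or an initial segment of $\sigma_s$. Hence inserting sheets along a slit, or attaching a finite leaf along a lift of a parallel, never joins two pieces.

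A model is \emph{separated} if, for some $n$, the $p_s$ with $s$ preperiodic lie in distinct pieces of level $n$ in all its sufficiently large blow-ups. This depends only on the equivalence class, and for a stationary model the blow-ups are unnecessary. A configuration is separated if its type is.

\begin{lem}\label{activate}
Let $g$ be separated and let $\Lambda'\supset\Lambda$ be admissible. There are separated configurations with active set $\Lambda'$ arbitrarily close to $g$. The domains of labels not previously present may be started from any small disjoint discs in the margin.
\end{lem}

\begin{proof}
Give each new label such a disc. For each $u\in\Lambda'\setminus\Lambda$, attach a leaf with $a\in W_{h(u)}$ and with $v$ near $\partial B$. Then let the gate of this leaf absorb $W_u$. A large closed disc in $W_u$ is now mapped into the interior of one in $W_{h(u)}$, so new cycles are attracting. This gives a configuration, and the points $v$ are new free critical values.

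In its type, a piece of level $2$ misses the lifts of the arcs $\beta$. It therefore lies in a single leaf or in the old surface. Each new preperiodic label is alone in its leaf. For an old one, the piece of level $n+1$ and its images down to level $2$ lie in the old surface. So this piece lies in the old piece of level $n$.
\end{proof}

From here to the end of Section \ref{joining} we fix an open set $\mathcal N$ of configurations. A model is \emph{realizable} if it is equivalent to the type of a member of $\mathcal N$. Deformations transport isotopy classes of arcs and of their lifts, and thin zones miss any arc disjoint from the slits. So we may transfer such arcs from a realizable model to a configuration. Each surgery below is chosen small in terms of everything done before it, and we remain in $\mathcal N$.

\begin{lem}\label{switch}
Let $M$ be realizable and $s\in\Lambda$. Let $\sigma$ be a spoke of $h(s)$, and let $\tau$ be a lift of $\sigma$ that starts at $p_s$ and is otherwise disjoint from the slits. Blow up $\tau_s$ sufficiently many times, and then take $\tau$ as the slit of $s$. The resulting model is realizable.
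\end{lem}

\begin{proof}
Transfer $\sigma$ and $\tau$ to a configuration. Let $\beta$ be a short final segment of $\sigma$, starting at $v$, and open along the corresponding segment of $\tau$. Let $W_{h(s)}$ absorb a disc about $v$ along $\sigma$, using the old gate if $h(s)=s$. Finally, close the old gate of $W_s$.

Now $W_{h(s)}$ contains an arc from $D_{h(s)}$ to $v$ in the class of $\sigma$. Its lift in the class of $\tau$ starts in $W_s$ and runs into the new tract. So this tract lies in $W_s$, and we have a configuration. Over the complement of the enlarged discs $D_t$, its surface is the old one with two changes. The helicoid at the old gate has been cut down to finitely many sheets, and a new helicoid has been inserted along $\tau$. This is the model in the statement.
\end{proof}

\begin{lem}\label{leaf}
Let $M$ be realizable. Let $\beta$ be an arc in the margin, free of marked points, from a point $v$ to $\partial B$. Let $\lambda$ be a lift of $\beta$ disjoint from the slits, and let $t\in\Lambda\cup T$. Glue crosswise along $\lambda$ the $e$-fold cover of $B$ branched over $p_t$. For all large $e$ the resulting model, in which $v$ is a free critical value, is realizable.
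\end{lem}

\begin{proof}
After a deformation, $\beta$ is as short as we wish. Attach a leaf with $a\in D_t$, and close its gate.
\end{proof}

We will move free critical values along paths. This is done in small steps. Each step postcomposes $F$ with a push supported in a small disc, but only on the component of the preimage that contains the critical point. Thus $F$ changes only near the path of the critical point.

In a stationary model, a chain $x_0,\dots,x_m$ is \emph{parked} at $\sigma_t$ if $x_0$ is joined to $\sigma_t$ by a short arc with the following properties. Its forward images are short arcs joining $x_i$ to $\sigma_{h^i(t)}$, and they meet no other marked point and do not cross $\partial\Om$. Its lifts at the critical point do not end on a slit.

\begin{lem}\label{absorb}
Let $M$ be stationary and realizable, with a chain parked at $\sigma_t$. Let $\alpha$ be the arc that follows $\sigma_t$ from $p_t$ and then steps across to $x_0$. Suppose the two lifts of $\alpha$ ending at the critical point do not both start at marked points. Move the critical value along $\alpha$ to $p_t$ and delete the chain, so that the initial points of these lifts merge. The resulting model is realizable.
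\end{lem}

\begin{proof}
The arc $\alpha_i=F^i(\alpha)$ follows $\sigma_{h^i(t)}$ and then steps across to $x_i$. In a configuration realizing $M$, let $W_{h^m(t)}$ absorb a disc about $x_m$ along $\alpha_m$. This domain then contains an arc to $x_m$ in the class of $\alpha_m$. Lifting repeatedly, we see that $W_{h^i(t)}$ contains an arc to $x_i$ in the class of $\alpha_i$, for each $i$. So the new disc $D_t$ contains $x_0$ and is isotopic to a neighborhood of $\alpha$. The hypothesis on the lifts keeps the domains $W_s$ distinct, and the new type is as stated.
\end{proof}

\begin{lem}\label{tails}
Let $M$ be stationary and realizable, with $\Lambda\ne\emptyset$, and put
\[\Lambda^*=\Lambda\cup\{h^i(u):u\in T,\ 0\le i\le n\}.\]
The following construction gives a stationary realizable model with active set $\Lambda^*$.

Blow up the slits on their left sides. Give each new label a point near $\partial B$ and a short spoke. For each $u\in\Lambda^*\setminus\Lambda$, take a lift of $\sigma_{h(u)}$ in one of the new zones. Stretch $\Om$ along an arc in the margin that avoids the spokes, until this lift becomes an initial segment of $\sigma_u$. Take that segment as the slit $\tau_u$.
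\end{lem}

\begin{proof}
The active spokes cut the margin into sectors, each of which borders the left side of one of them. Every sheet of a zone contains a lift of every short spoke. So with enough sheets we can choose the lifts and disjoint stretching arcs. In a configuration, take small discs near $\partial B$ as the domains of the new labels. Open along the chosen lifts, and let the new gates absorb the domains $W_u$.
\end{proof}

Note that the new points $p_u$ are not critical points of this model. The labels of $\Lambda\cup T$ now have depth greater than $n$.

\section{Moving a critical value}\label{moving}

A \emph{track} for a chain $x_0,\dots,x_m$ is a sequence of Jordan curves $\delta_i\ni x_i$ containing no other marked points, such that $\delta_m$ lies in the margin and each $F:\delta_i\to\delta_{i+1}$ is a covering. It is \emph{transverse} if spokes can be chosen so that each spoke, and each arc $F(\tau_s)$, crosses each $\delta_i$ at most once.

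In a stationary model, take any Jordan curve $\delta_m$ in the margin that contains $x_m$ and no other marked point, and crosses each spoke at most once. Its successive lifts through $x_{m-1},\dots,x_0$ form a transverse track.

Blow-ups can be made to preserve a transverse track. Indeed, if $\tau_s$ crosses $\delta_i$, then the preimage of $\delta_{i+1}$ in the inserted sheets is one arc across the zone, and we lay this arc along $\delta_i$. We always do so.

When $x_0$ moves along $\delta_0$, each $x_i$ moves along $\delta_i$. Such a motion is usually not a deformation, because points of the chain cross slits. The main step of the paper is that these crossings do no harm.

\begin{prop}\label{drag}
Let $M$ be a realizable model with a transverse track for one of its chains. Move $x_0$ along $\delta_0$ in one direction, through any finite distance. Suppose that the critical point never meets a slit, and that no point of the chain ends on a slit. Then the resulting model is realizable.
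\end{prop}

\begin{proof}
If no point of the chain meets a slit, the motion is a deformation. Otherwise we use induction on the largest depth $d$ of a point of the chain that meets a slit. Let $x$ be this point. By subdividing the motion, we may assume that $x$ makes just one crossing, say of $\tau_s$ from left to right.

The points of greater depth and the critical point travel along compact sets disjoint from the slits. All zones below are taken thin enough to miss these sets, and to miss the initial and final positions of all marked points. Blowing up then changes neither the path of $x$ nor the final positions.

Let $\sigma$ be a spoke of $h(s)$ as in the definition of transversality. Blow up $\tau_s$ so many times that the zone contains a lift $\tau$ of $\sigma$ starting at $p_s$ and lying to the left of $\tau_s$. This does not change the equivalence class. Run the motion until $x$ lies between $\tau$ and $\tau_s$. Stop at a moment when no point of the chain is on $\sigma$, on $\tau$ or on a slit.

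So far $x$ has met no slit. The points of smaller depth may have crossed slits many times, since $F(x)$ goes once around its curve for each sheet that $x$ crosses. By the inductive hypothesis, the present model is realizable.

By Lemma \ref{switch}, we may blow up $\tau_s$ some further finite number of times and take $\tau$ as the slit of $s$. The track is still transverse, since $\tau$ is a lift of $\sigma$ and lies in a thin neighborhood of $\tau_s$. Now $x$ is on the right of the new slit, so it meets no slit during the rest of the motion. The inductive hypothesis applies again, and the final model is realizable.

At the end the zone contains no marked point other than $p_s$. So the final model is a blow-up of the one we want, with a slit moved across a fan. The two are equivalent.
\end{proof}

\begin{lem}\label{slide}
Let $M$ be stationary and realizable, with a chain $x_0,\dots,x_m$ parked at $\sigma_t$. Suppose $u=h^m(t)$ is active. Move $x_0$ towards $p_t$ along a parallel until it is parked at depth $m+1$, and add the new last point to the chain. The resulting model is realizable.
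\end{lem}

\begin{proof}
Choose $w$ in the margin next to $\sigma_{h(u)}$, on the same side as the chain. In a configuration, apply Lemma \ref{stretch} at the gate of $W_u$, along $\sigma_u$, with $x=x_m$. Take $\tilde x$ to be a preimage of $w$ on that side of the gate.

Extend $\psi$ to a homeomorphism of $B$. Then $g\circ\psi^{-1}$ is conjugate to $\psi^{-1}\circ g$, and $\psi^{-1}$ pushes $x_m$ along the side of $\sigma_u$ to $\tilde x$. Lifting this push repeatedly slides the whole chain along the spokes. Hence the new type is the model we want, except that $\tau_u$ has been blown up and $x_m$ lies inside its zone instead of beside it.

Choose a transverse track whose last curve passes through $w$ and surrounds $\Om$. A motion along it brings $x_m$ out of the zone. The points of greater depth and the critical point move only slightly, so Proposition \ref{drag} applies.
\end{proof}

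\section{Joining two components}\label{joining}

\begin{prop}\label{join}
Let $g$ be a separated configuration and let $s_0\in\Lambda$. Let $K\subset\Om$ be a continuum that meets no $W_s$ and satisfies $g(K)\subset W_{h(s_0)}$. Then there are separated configurations arbitrarily close to $g$ for which $K\subset W_{s_0}$.
\end{prop}

\begin{proof}
Let $\mathcal N$ be a small neighborhood of $g$ and put $t_0=h(s_0)$. Take a stationary model equivalent to the type of $g$. Let $q\in F^{-1}(p_{t_0})$ correspond to the component of $g^{-1}(W_{t_0})$ that contains $K$. We call the present labels and free critical values \emph{old}, and $\Lambda$ denotes the present active set throughout. We will pass through a sequence of realizable stationary models.

\medskip\noindent\emph{Step 1: guards.} Let $c_s$ be a free critical value parked on the right of $\sigma_{h(s)}$. Let $\rho_s$ be a parallel from $c_s$ to $\partial B$ on that side. The two lifts of $\rho_s$ at the critical point form a crosscut $\Gamma_s$ of $\Om$.

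We say that $c_s$ \emph{guards} $s$ if one side $G_s$ of $\Gamma_s$ contains $\tau_s$, contains no critical point but $p_s$, and meets neither $q$ nor any other old slit. We construct a guard for each $s\in\Lambda$.

Blow up all the slits so that each has at least two new sheets on both sides. Fix $s$, put $t=h(s)$, and let $d$ be the local degree at $p_s$. The lifts of $\sigma_t$ from $p_s$ divide $\Om$ into $d$ sectors. Number them $1,\dots,d$, starting on the right of the slit. Sectors $1$, $2$, $d-1$ and $d$ lie in the zone.

Take $c_s$ in the margin, just to the right of $\sigma_t$. By Lemma \ref{leaf}, attach a leaf of degree $e\ge d$, branched over $p_t$, along the lift of $\rho_s$ next to the common side of sectors $1$ and $2$. By Lemma \ref{slide}, move $c_s$ inwards until it has a transverse track whose first curve $\delta_0$ surrounds $p_t$ and no other marked point. There are two cases.

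If $t$ is preperiodic, then by separation the piece of some level $m$ that contains $p_t$ contains no other marked point. Bring $c_s$ to depth $m$, and let $\delta_m$ surround $\Om$ and all other marked points. If $t$ is not preperiodic, then $p_t$ has a finite depth $m$. Bring $c_s$ close to $p_t$, and let $\delta_m$ be a small circle about the terminal point $F^m(p_t)$.

Take a curve just outside $\delta_0$. The component of its preimage that surrounds $p_s$ covers it $d+e$ times. Outside this component, the lifts of $\sigma_t$ divide $\Om$ into $d+e$ parts. In cyclic order, these are the outer part of sector $1$, the $e$ sheets of the leaf, and the outer parts of sectors $2,\dots,d$. The two halves of $\Gamma_s$ run next to the two lifts that bound the sheets of the leaf.

During one turn of $c_s$ around $\delta_0$, both halves of $\Gamma_s$ advance by one part, and the critical point crosses one sector at $p_s$. Make $d-2$ turns, in the direction that takes the critical point away from the slit. It crosses sectors $2,\dots,d-1$ and meets no slit, so Proposition \ref{drag} applies.

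Afterwards, the side of $\Gamma_s$ containing $\tau_s$ consists of $d-2$ sheets of the leaf, the outer parts of sectors $d$ and $1$, and an inner region whose only critical point is $p_s$. Thus $c_s$ guards $s$. These changes do not affect separation or the guards already made. We may take the arcs $\rho_s$ disjoint, and then the regions $G_s$ are disjoint.

\medskip\noindent\emph{Step 2: a common depth.} Fix $n$ greater than the depths of all free critical values. Apply Lemma \ref{tails}, with stretching arcs that avoid the parallels to the right of the spokes. All old labels now have depth greater than $n$. The new slits lie in the regions $G_s$, to the left of the $\tau_s$. The critical values are still the guards, the old free critical values, and points $p_t$ with $t$ old.

By Lemma \ref{slide}, bring every guard to depth $n$. This prolongs $\rho_s$ and $\Gamma_s$ and keeps the guarding property. All points of $\rho_s$ have depth at most $n$, and the forward orbit of $\rho_s$ runs alongside spokes.

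\medskip\noindent\emph{Step 3: removing the old free critical values.} Let $c$ be an old free critical value of least depth $m$. Every critical value has depth at least $m$. The preimage of a disc containing all the critical values is a disc, so $F^{-m}(B)$ is a disc. Take a transverse track for $c$ whose last curve surrounds $\Om$ and all other marked points. Then $\delta_0$ surrounds $p_t$ for every old $t$, and so crosses $\sigma_t$.

Move $c$ along $\delta_0$ in the direction in which spokes are approached from the left, until it is parked at the first old spoke. The arcs $\rho_s$ run close to the right sides of old spokes, so $c$ crosses none of them. Its critical point therefore stays outside all the $G_s$, and in particular off all slits. Proposition \ref{drag} applies.

Now apply Lemma \ref{absorb}. The lifts concerned lie outside the $G_s$, so neither starts at a marked point. (If one starts at $q$, we call the merged point $q$.) The map is unchanged on the $G_s$, and the guards remain guards. Repeat until the guards are the only free critical values.

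\medskip\noindent\emph{Step 4: reaching $q$.} Choose a transverse track for $c_{s_0}$ whose last curve surrounds $\Om$. Choose this curve so that the arcs $F^n(\rho_s)$ in the margin lie outside it, except for the initial point when $s=s_0$. Every critical value has depth at least $n$. So $\delta_0$ bounds a disc $U$ that contains $p_t$ for every old $t$ and misses every $\rho_s$.

The only critical values outside $U$ are the $|\Lambda|$ guards, which are simple. By the Riemann--Hurwitz formula, $F^{-1}(U)$ has $|\Lambda|+1$ components. The crosscuts $\Gamma_s$ miss $F^{-1}(U)$ and divide $\Om$ into $|\Lambda|+1$ regions, each of which meets $F^{-1}(U)$. Hence each $G_s$ contains one component, and there is exactly one more component, $C$. It contains $q$, and its boundary meets no slit.

Let $U'$ be the component in $G_{s_0}$. The critical point $z$ over $c_{s_0}$ is the common point of $\partial C$ and $\partial U'$. The only preimage of $p_{t_0}$ in $U'$ is $p_{s_0}$.

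Let $k$ be the degree of $F:C\to U$. Blow up $\tau_{s_0}$ by $k+2$ sheets on its right side. This does not change $C$. Move $c_{s_0}$ around $\delta_0$ in the direction that takes $z$ along $\partial U'$ towards the right side of $\tau_{s_0}$. For $k+1$ turns the critical point meets no slit.

Meanwhile $z$ goes all the way around $\partial C$. The arc $\sigma_{t_0}\cap U$ has $k$ lifts in $C$, and $z$ passes the endpoint of each. One of these lifts starts at $q$. Stop just before $z$ reaches its endpoint, so that $c_{s_0}$ is parked at $\sigma_{t_0}$. By Proposition \ref{drag}, this model is realizable.

The two lifts of the arc $\alpha$ in Lemma \ref{absorb} now start at $q$ and at $p_{s_0}$. That lemma gives a configuration in $\mathcal N$ with $K\subset W_{s_0}$.

It remains to check separation. For $s\in\Lambda\setminus\{s_0\}$, Step 4 has not touched $\Gamma_s$ or the forward orbit of $\rho_s$, and neither do thin blow-ups. The points of $\Gamma_s$ have depth at most $n+1$, so $\Gamma_s$ misses all pieces of level $n+2$. It also separates $p_s$ from the points of all other preperiodic labels. Hence these labels lie in distinct pieces of level $n+2$.
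\end{proof}

\section{Enlarging the domain}\label{enlarging}

We need a form of Runge's theorem with control of the critical values.

\begin{lem}\label{runge}
Let $L$ be a closed Jordan domain with analytic boundary, and let $u$ be holomorphic and non-constant near $L$. Suppose finitely many disjoint smooth arcs in $L$ are given, each ending orthogonally on $\partial L$. Suppose that along each of them $\re(\overline\omega u)$ has positive derivative, for some $|\omega|=1$ depending on the arc.

For small $\varepsilon>0$ and any $A<\infty$ there is a polynomial $P$ with these properties.
\begin{enumerate}[(1)]
\item $|P-u|<2$ on $L$, and $|P-u|<\varepsilon$ at points of $L$ whose distance from $\partial L$ is at least $\varepsilon$.
\item $|P|>A$ at points whose distance from $L$ is at least $\varepsilon$.
\item Every critical point of $P$ lies in $L$, within $\varepsilon$ of $\partial L$ or of a critical point of $u$, and $|P-u|<\varepsilon$ there.
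\item Each arc can be replaced by one in its $3\varepsilon$-neighborhood, with the same initial point, ending at distance $2\varepsilon$ from $L$, along which $\re(\overline\omega P)$ has positive derivative.
\end{enumerate}
\end{lem}

\begin{proof}
By Runge's theorem we may assume that $u$ is a polynomial. Let $\Phi$ be the Riemann map from the exterior of $L$ to the exterior of the unit disc. It extends univalently across $\partial L$. Let $\Phi_N$ be the Faber polynomials of $L$. They tend to $0$ locally uniformly in $\inte L$. Moreover $\Phi_N-\Phi^N$ and its derivative tend to $0$ uniformly on a neighborhood of $\overline{\C\setminus L}$ (see \cite{Gai}). Put $P=u+\Phi_N$ with $N$ large. Then (1) and (2) hold.

Outside $L$ we have $|\Phi_N'|>|u'|$ for large $N$, so $P$ has no critical point there. At a critical point near $\partial L$, the quantity $N\Phi^{N-1}\Phi'$ is bounded, so $\Phi_N=o(1)$. Elsewhere in $L$ we use Hurwitz's theorem. This proves (3).

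For (4), adjust the end of the arc slightly so that it follows a curve $\arg\Phi=\theta$ with $e^{iN\theta}=\omega$, and continue along that curve. Such $\theta$ are $2\pi/N$ apart. On this part of the arc $\re(\overline\omega\Phi^N)$ increases, and the derivative of $\re(\overline\omega u)$ has a positive lower bound. On the rest of the arc $\Phi_N'\to0$.
\end{proof}

\begin{prop}\label{enlarge}
Let $g:\Om\to B$ be a separated configuration and let $X\subset B$ be a closed disc. Arbitrarily close to $g$ there are separated configurations $g^+:\Om^+\to B^+$, with $B^+$ as large as we wish, such that
\[X\subset\Om^+,\qquad \overline{\Om^+}\subset B.\]
The closures of the terminal domains lie in $B$, and no chain of $g^+$ meets $S\setminus B$.
\end{prop}

\begin{proof}
Enlarge $X$ so that its interior contains $\overline\Om$, the chains and the closures of the terminal domains. By Lemma \ref{activate}, make the terminal labels active. Keep $\overline\Om$ inside $X$ while doing so, and place the new terminal domains and the new free critical values outside $X$.

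Fix discs $D_s$. Those of active labels lie in $\inte X$. By the last part of Lemma \ref{stretch}, move every gate outside $X$ along an arc that crosses $\partial X$ once. We still call the configuration $g$. Choose concentric discs $B_2\Subset B_1\Subset B$ such that $B_2$ contains $X$, $\overline\Om$, the chains and the closed terminal domains.

We now fix the accuracy required on a large compact subset of $\inte X$. It is chosen so that the relations $g(D_s)\subset\inte D_{h(s)}$ persist and the chains move little. By Lemma \ref{graft}, there is $\delta>0$ such that opening along $|\Lambda|$ arcs of diameter less than $\delta$ achieves this accuracy. The same $\delta$ works for every domain between $X$ and $B$.

Close all gates. For a gate over $a$, use the segment from $a$ to $\partial B$ on a ray $\omega\mathbb R_{\ge0}$. Take the orders so large that the seams lie outside $X$ and have diameter less than $\delta/2$. Call the resulting proper map $g_0$, and put $L_1=g_0^{-1}(\overline{B_1})$.

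On the seam belonging to $s$, choose a point $y_s$ close to the branch point. It is joined to $D_s$ by a path that $g_0$ maps into $\inte D_{h(s)}$. The seam from $y_s$ onwards meets $\partial L_1$ orthogonally, and $\re(\overline\omega g_0)$ increases along it.

Apply Lemma \ref{runge} to $g_0$ on $L_1$ with these arcs and $A=R+1$, obtaining $P_1$. The critical values of $P_1$ are near those of $g_0$ or near $\partial B_1$. Choose a closed analytic Jordan domain $L_2\subset B_2$ that contains $X$, the $\varepsilon$-neighborhood of $L_1$ and the new arcs. Choose it so that the arcs end orthogonally on $\partial L_2$, and so that it avoids the terminal domains and the points of chains outside $X$. Then $|P_1|>R+1$ on $\partial L_2$.

Take $B^+=D(0,R^+)$ with $R^+>\max_{L_2}|P_1|+3$. Apply Lemma \ref{runge} to $P_1$ on $L_2$, with $A=R^+$ and a much smaller $\varepsilon$, obtaining $P_2$. All critical values of $P_2$ lie in $B^+$, and each is near a critical value of $g_0$ or outside $\overline{B_2}$. Thus $\Om^+=P_2^{-1}(B^+)$ is a Jordan domain that contains $L_2$ and is only slightly larger.

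From each $y_s$ an arc of diameter less than $\delta$ leads to $\partial\Om^+$. The map $P_2$ is injective on it, because $\re(\overline\omega P_2)$ increases. Open along these arcs, and call the result $g^+$. By the choice of $\delta$ we have the required accuracy. The paths from $D_s$ to $y_s$ now lead into the new tracts, so each new gate belongs to the correct domain.

The critical values outside $\overline{B_2}$ lie in the margin. An old chain that ended in $X$ gains one more point, which lies outside $\overline{B_2}$. By a generic small change of $P_2$, we may assume that its critical points are simple, with distinct values, and that these values avoid $S\setminus B$. By precomposing $g^+$ with a conformal map near the identity, we can move the new last points of the chains independently. So the chains may be assumed disjoint from each other and from $S\setminus B$.

Let $\Om'$ be the component of $(g^+)^{-1}(B_2)$ that contains the active discs $D_s$. Over $B_2$, we have closed the gates of $g$, perturbed slightly, and reopened along the same seams. The embedding is close to the old one on a large disc, and the rest of $\Om'$ contains no marked point. Hence $g^+:\Om'\to B_2$ has the same type as $g$. In particular the domains $W_s$ remain distinct, and $g^+$ is a configuration.

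Since $\Om^+\subset B_2$, a piece of level $n+1$ for $g^+$ that contains a preperiodic label lies in a piece of level $n$ for this restriction. So $g^+$ is separated.
\end{proof}

\section{Passing to the limit}\label{limit}

Let $\Delta$ be a disc and $2\Delta$ the concentric disc of twice the radius. A configuration \emph{decides} $\Delta$ if either $\overline\Delta$ lies in some $W_s$, or some iterate maps a point of $2\Delta$ to a repelling fixed point. Both conditions are open.

\begin{lem}\label{decide}
Let $g$ be separated, with $\Lambda\neq\emptyset$ and $\overline{2\Delta}\subset\Om$. Then there are separated configurations arbitrarily close to $g$ that decide $\Delta$.
\end{lem}

\begin{proof}
The components of the sets $g^{-j}(W_t)$ are pairwise equal or disjoint. Suppose first that they cover $\overline\Delta$. Then $g^j(\overline\Delta)\subset W_t$ for some $j$ and $t$. Choose continua $K_0=\overline\Delta,K_1,\dots,K_j\subset W_t$ with $g(K_i)\subset\inte K_{i+1}$. These inclusions persist under small perturbations.

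Suppose $K_{i+1}\subset W_r$. Since $h$ is onto, Lemma \ref{activate} lets us assume that some $s\in h^{-1}(r)$ is active. Either $K_i$ already lies in the domain of some label, or Proposition \ref{join} puts it in $W_s$. After $j$ steps, $\Delta$ is decided.

Now suppose that some $z\in\overline\Delta$ is never mapped into any $W_t$. We claim that every neighborhood of $z$ has an iterate that meets the margin. This is clear if the orbit of $z$ leaves $\Om$.

Otherwise, let $Y$ be the complement in $B$ of the discs $D_s$ and the chains. Then $g:g^{-1}(Y)\to Y$ is a covering, and $g^{-1}(Y)\subset Y\cap\Om$. The orbit of $z$ stays in a compact subset of $Y$, so $g$ expands the hyperbolic metric of $Y$ uniformly along it. Hence $(g^j)'(z)\to\infty$, and no neighborhood of $z$ stays in $\Om$ forever. Some iterate of any small disc about $z$ therefore meets $\partial\Om$, and so meets the margin.

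Thus an iterate maps a point of $2\Delta$ to a point $x$ of the margin, which we may take to be on no chain. Choose $r$ so that $D(x,r)$ lies in the margin and misses the chains. Apply Lemma \ref{stretch} at any gate, with $V=D(x,r/10)$ and $g(\tilde x)=x$. The type is unchanged, and $x$ becomes a fixed point.

The inverse branch fixing $x$ is univalent on $D(x,r)$, and its image omits a point at distance $r/10$ from $x$. By Koebe's theorem its derivative at $x$ has modulus at most $4/10$. So $x$ is repelling. If the perturbation is small, some point of $2\Delta$ is still mapped to $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the discs with rational centers and radii as $\Delta_1,\Delta_2,\dots$. Begin with a disc $B$ that meets $S$, a small disc $\Om\Subset B$ whose closure misses $S$, an affine map of $\Om$ onto $B$, and $\Lambda=\emptyset$. Stage $n$ consists of three operations, each producing a separated configuration.

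(a) By Lemma \ref{activate}, make all labels in $S\cap B$ active. The points of $S\cap B$ not treated earlier lie in the margin and on no chain, and we keep them there while doing so. Let the gate of $W_s$ absorb a small disc about each such point $s$. This does not change the type, and now $s\in W_s$ for all $s\in S\cap B$.

(b) By Lemma \ref{decide}, decide each of $\Delta_1,\dots,\Delta_n$ whose closed double lies in $\Om$.

(c) Apply Proposition \ref{enlarge}, with $X\supset D(0,R-1)$ and $R^+>R+1$.

Let $g_n$ be the resulting configuration. Choose discs $D_s^n\subset W_s$ as in Section \ref{conf}. Take their interiors to contain the discs $D_s^{n-1}$, the points of $S$ already absorbed by $W_s$, and the closed discs $\overline{\Delta_i}$ already placed in $W_s$.

We make all later perturbations so small that the $g_n$ converge locally uniformly to an entire function $f$, and that $f$ retains the finitely many open conditions recorded at each stage. These are the inclusions $g_n(D_s^n)\subset\inte D_{h(s)}^n$, the existence of the preimages of repelling fixed points found in (b), and the fact that some value is taken at least $n$ times. The last holds because $g_n$ has a gate, and it makes $f$ transcendental.

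Put $U_s=\bigcup_nD_s^n$. These are pairwise disjoint domains with $s\in U_s$ and $f(U_s)\subset U_{h(s)}$. If $s$ has period $p$, then $f^p$ maps each $D_s^n$ into its own interior for large $n$, so $U_s$ lies in an attracting basin. If $s$ has an infinite orbit, then the maps $f^j|_{U_s}$, $j\ge1$, omit the open set $U_s$ and form a normal family. It follows that every $U_s$ lies in the Fatou set.

Conversely, let $z$ be in the Fatou set. Choose $i$ so that $z\in\Delta_i$ and $2\Delta_i$ lies in the Fatou set. This disc was decided at some stage, and $2\Delta_i$ contains no preimage of a repelling fixed point. So $\Delta_i\subset U_s$ for some $s$. The Fatou set is therefore the disjoint union of the domains $U_s$, and these are its components.
\end{proof}

\end{document}
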